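# The linear programming bounds for binary codes and sphere packings are not asymptotically tight

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every relative distance $\delta\in(0,\frac12)$, the asymptotic rate of binary codes is strictly smaller than the optimal rate of Delsarte's linear program. We also prove that the sphere packing density in $\mathbb R^n$ is exponentially smaller than the optimal Cohn–Elkies bound. Both theorems improve the best known upper bounds by an exponential factor.

## 1. Introduction

Let $A(n,d)$ be the largest size of a binary code of length $n$ and distance at least $d$, and let $A_{\rm LP}(n,d)$ be the value of Delsarte's linear program [De]. Put
$$R(\delta)=\limsup_n \tfrac1n\log_2A(n,\lfloor\delta n\rfloor),\qquad R_{\rm LP}(\delta)=\limsup_n \tfrac1n\log_2A_{\rm LP}(n,\lfloor\delta n\rfloor).$$
Let $\Delta_n$ be the largest density of a sphere packing in $\mathbb R^n$.

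**Previous results.** The Hamming, Elias–Bassalygo and McEliece–Rodemich–Rumsey–Welch bounds [MRRW] all come from solutions of Delsarte's dual program; see Chailloux and Debris-Alazard [CD]. In 2026 the MRRW bounds were improved by OpenAI [OAI, Ch. 2], by Alrabiah and Guruswami [AG], and by Gay, Jeronimo and Liu [GJL]. Salmon [S1, S2] then computed $R_{\rm LP}$ exactly. For example, $R_{\rm LP}(\frac12-\frac1\pi)=\frac12$. The inequality $R\le R_{\rm LP}$ is the best known upper bound.

For packings, [OAI, Ch. 1] improved the Kabatiansky–Levenshtein bound [KL]. It proved the conjecture of [ACHT] that the Cohn–Elkies program [CE] has value $(e/2\pi)^{n/2+o(n)}=2^{-(0.6044\ldots+o(1))n}$. This is the best known upper bound on $\Delta_n$.

In both problems, then, no choice of dual solution can improve the exponent. We show that the true exponents are smaller.

**Theorem A.** *For every $\delta\in(0,\frac12)$, we have $R(\delta)<R_{\rm LP}(\delta)$.*

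**Theorem B.** *We have $\limsup_n\Delta_n^{1/n}<\sqrt{e/2\pi}$.*

The theorems apply to all codes and all packings, with no linearity or lattice assumption. We do not compute the gaps, and those implicit in the proofs are very small.

**Method.** A configuration attaining the linear programming exponent must have a distance distribution with two properties. It is *flat*: it does not exponentially exceed that of a random set. It also *oscillates*, with subexponential relative amplitude, at a whole interval of frequencies.

For an actual set these properties are incompatible (Propositions 3 and 11). Oscillation passes from the set to its iterated sumsets, whereas flatness forces the sumsets to be too dense to oscillate at certain frequencies. We may therefore use a test function that violates the linear programming constraints at those frequencies.

The obstacle problem of §4 is Salmon's [S2]. The Mellin multipliers of §6 follow the approach of [OAI, Ch. 1]. We also use the random centres of Elias and Bassalygo, Lindeberg's replacement method, and Vinogradov's amplification of bilinear sums. Beyond textbook analysis, the proofs rely on one cited result, a theorem of Bergweiler and Eremenko stated in §4.

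**Conventions.** From now on logarithms are natural, and $H$ is the binary entropy. All parameters are fixed before $n\to\infty$. We write $X\lesssim Y$ if $X\le e^{o(n)}Y$. We write $X\ll Y$ if $X\le e^{-\kappa n}Y$ for some $\kappa>0$ and all large $n$. Both relations are uniform in summation and integration variables.

## 2. Two lemmas on sums

For a random vector $X$, let $S_m(X)$ be the sum of $m$ independent copies of $X$.

**Lemma 1.** *Let $X,U,N$ be independent. Suppose that $X+N$ and $U+N$ have densities $f$ and $f_0$ with respect to Lebesgue or counting measure, and put $D=\int f^2/f_0$. Then for every Borel set $E$,*
$$\Pr(S_m(X)+N\in E)\le D\,\Pr(S_m(U)+N\in E)^{2^{-m}}.$$

*Proof.* Let $Z$ be independent of $X,U,N$. Cauchy–Schwarz applied to $\int f(x)\Pr(x+Z\in E)$ gives
$$\Pr(X+N+Z\in E)\le D^{1/2}\Pr(U+N+Z\in E)^{1/2}.$$
Replace the copies of $X$ one at a time, and use $D\ge1$. ∎

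The important feature is that a single copy of the noise $N$ serves for all $m$ summands.

For independent $X,Y$, let $\beta_\omega(X,Y)$ be the supremum of $|\mathbb E\,\alpha(X)\alpha'(Y)e^{i\omega X\cdot Y}|$ over complex functions with $|\alpha|,|\alpha'|\le1$.

**Lemma 2.** $\beta_\omega(X,Y)^m\le\beta_\omega(S_m(X),Y)$.

*Proof.* By Jensen's inequality, the $m$-th power of such a modulus is at most $\mathbb E_Y|\mathbb E_X\alpha(X)e^{i\omega X\cdot Y}|^m$. Remove the absolute value with a unimodular function of $Y$, expand the power, and condition on $S_m(X)$. ∎

## 3. An inequality for nonnegative measures on the cube

Let $\nu$ denote the Bernoulli($p$) law, and also its $n$-fold product. Fix an integer $K\ge2$. For a nonnegative measure $\mu$ on $\{0,1\}^n$ put
$$D(\mu)=\sum_{e,e'}\mu(e)\mu(e')k(e,e'),\qquad k(e,e')=\prod_{i=1}^n\Big(1-\frac1K+\frac{\mathbf 1[e_i=e_i']}{K\nu(e_i)}\Big).$$
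If $X\sim\mu$, $U\sim\nu$, and $N$ is uniform on $\{0,\dots,K-1\}^n\subset\mathbb Z^n$, then $D(\mu)$ is the quantity $D$ of Lemma 1. Indeed, in each coordinate the values $1,\dots,K-1$ contribute $1-1/K$, and the values $0$ and $K$ contribute the last term. In particular, $D(\mu)$ is at least the square of the total mass of $\mu$.

**Proposition 3.** *Fix $p_1\in(0,\frac12]$, $K$, and $\theta_0$ with $\theta_0/\pi$ irrational. There is a neighbourhood $I_0$ of $\theta_0$ such that, uniformly in $\theta\in I_0$, $p\in[p_1,\frac12]$ and $\mu,\mu'\ge0$,*
$$\Big|\sum_{e,e'}\mu(e)\mu'(e')e^{i\theta|e\oplus e'|}\Big|\ll\sqrt{D(\mu)D(\mu')}.$$

*Proof.* By homogeneity, assume that $\mu,\mu'$ are the laws of independent vectors $X,X'$. Take $m\ge K^2$, and put $S=S_m(X)$ and $S'=S_m(X')$, with sums in $\mathbb Z^n$. We have $|e\oplus e'|=|e|+|e'|-2e\cdot e'$. So two applications of Lemma 2 bound the $m^2$-th power of the left side by $\beta_{-2\theta}(S,S')$.

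The point masses of $S_m(U)+N$ are at most $(C_1/\sqrt m)^n$, where $C_1=C_1(p_1)$. Call a point $s$ *good* if
$$\Pr(S=s)\le(2KC_1/\sqrt m)^n\quad\text{and}\quad\|s-mp\mathbf 1\|_2\le3\sqrt{mn}.$$
At most $(2KC_1/\sqrt m)^{-n}$ points violate the first condition. Their sumset with the support of $N$ has probability at most $2^{-n}$ under $S_m(U)+N$. If $S$ violates the second condition, then $\|S+N-mp\mathbf 1\|_2>2\sqrt{mn}$. For $S_m(U)+N$ this event is exponentially unlikely, by Hoeffding's inequality. Lemma 1 therefore gives $\Pr(S\text{ is not good})\ll D(\mu)$. The same argument applies to $S'$.

Put $\gamma(a)=e^{-(a-mp)^2/m}$ and $M=(\gamma(a)\gamma(b)e^{-2i\theta ab})_{a,b\in\mathbb Z}$. A good point has $\prod_i\gamma(s_i)\ge e^{-9n}$. The good part of each law has $\ell^2$ norm at most $(2KC_1/\sqrt m)^{n/2}$. So good pairs contribute at most
$$\big(2KC_1e^{18}\|M\|/\sqrt m\big)^n\tag{1}$$
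to $\beta_{-2\theta}(S,S')$. Bounding the row sums of $MM^*$, with Abel summation in $b$, gives
$$\|M\|^2\le\sum_{h\in\mathbb Z}e^{-h^2/2m}\min\Big(3\sqrt m,\frac2{|\sin\theta h|}\Big).$$
At $\theta=\theta_0$ the right side is $o(m)$, because $h\theta_0$ is equidistributed modulo $\pi$. For fixed $m$ it is continuous in $\theta$. Choose $m$, and then $I_0$, so that (1) is at most $2^{-n}$. Then $\beta_{-2\theta}(S,S')\ll D(\mu)D(\mu')$. Take $m^2$-th roots and use $D\ge1$. ∎

## 4. The potential theory of Delsarte's program

### 4.1 Polynomials and potentials

Write $P[j]$ for the coefficient of $z^j$ in $P$. For $P$ of degree at most $n$, put
$$P^\sharp(\zeta)=\Big(\frac{1+\zeta}2\Big)^nP\Big(\frac{1-\zeta}{1+\zeta}\Big),\quad\text{so that}\quad P(z)=\sum_kP^\sharp[k](1+z)^{n-k}(1-z)^k.$$
Let $C$ be a code with density $\rho=|C|/2^n$ and distance distribution $(A_j)$, where $A_0=1$. Put $a_j=A_j/\binom nj$. The MacWilliams–Delsarte identity reads
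$$\sum_ja_jP[j]=\sum_ka_k'P^\sharp[k],\qquad a'_k\ge0,\qquad a_0'P^\sharp[0]=\rho P(1).\tag{2}$$
Here $a_k'$ is the mean of $|C|^{-1}|\sum_{x\in C}(-1)^{x\cdot\xi}|^2$ over $|\xi|=k$.

By duality, $A_{\rm LP}(n,d)$ is the minimum of $2^nP(0)/P(1)$ over real $P$ with $P(1)>0$, all $P^\sharp[k]\ge0$, and $P[j]\le0$ for $j\ge d$.

For $0<s<1$ put $P_s(z)=P(sz)$. Both $1+sz$ and $1-sz$ are positive combinations of $1+z$ and $1-z$. So if $P^\sharp$ has nonnegative (or positive) coefficients, then so does $P_s^\sharp$.

A *potential* is a subharmonic function $v$ on $\mathbb C$ such that $v(\bar z)=v(z)$ and $v-\frac12\log(1+|z|^2)$ is finite and continuous on the Riemann sphere. Then
$$v^\sharp(\zeta)=v\Big(\frac{1-\zeta}{1+\zeta}\Big)+\log\Big|\frac{1+\zeta}2\Big|$$
is also a potential. Call $v$ *dominated* if $v(z)\le v(|z|)$ for all $z$. In that case $v(e^x)$ is convex, and
$$v^\vee(x)=\inf_{r>0}\,(v(r)-x\log r)$$
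is continuous on $[0,1]$. By Cauchy's estimate, $|P|\le e^{nv}$ then implies $|P[j]|\le e^{nv^\vee(j/n)}$.

**Theorem** (Bergweiler–Eremenko [BE, Thm. 1]). *A conjugation-symmetric probability measure on $\mathbb C$ whose logarithmic potential $v$ satisfies $v(z)\le v(|z|)$ is a weak limit of normalized zero-counting measures of polynomials with positive coefficients.*

**Lemma 4.** *Let $v$ be a dominated potential and $\eta>0$. There is a polynomial $q$, of some degree $L$ and with all coefficients positive, such that $|q|\le e^{L(v+\eta)}$ on $\mathbb C$ and $q\ge e^{L(v-\eta)}$ on $[0,\infty)$.*

*Proof.* Apply the theorem to the Riesz measure of $v$, which has mass 1. After scaling the polynomials, $L^{-1}\log|q|\to v$ in $L^1_{\rm loc}$. Hartogs' lemma, applied in the charts $z$ and $1/z$, gives the uniform upper bound. On $(0,\infty)$ these functions equal their maxima over circles, so they converge locally uniformly; see [BE, Appendix]. To include the endpoints $0$ and $\infty$, replace $q(z)$ by $(1+\epsilon z)^Lq\big(\frac{z+\epsilon}{1+\epsilon z}\big)$ with $\epsilon$ small and fixed. ∎

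If instead $v^\sharp$ is dominated, Lemma 4 gives a *dual approximant* of $v$. This is a polynomial $q$ of degree at most $L$ such that $q^\sharp$ has positive coefficients, $|q|\le e^{L(v+\eta)}$ on $\mathbb C$, and $q\ge e^{L(v-\eta)}$ on $[-1,1]$.

We also use the standard local form of Cramér's lower bound, which follows by keeping one term of the multinomial expansion. For fixed $q$ with $L+1$ positive coefficients,
$$q^m[j]\ge e^{-o(m)}\inf_{r>0}q(r)^mr^{-j}\qquad\text{uniformly in }0\le j\le mL.\tag{3}$$

### 4.2 The extremal potential

Fix $\delta\in(0,\frac12)$ and put $c=(1-R_{\rm LP}(\delta))\log2$. The Gilbert–Varshamov and MRRW bounds give $0<c<\log2$. Let $u$ be the supremum of all subharmonic minorants of
$$\psi(z)=\min\big\{\log^+|z|,\ -c+\log\max(|1+z|,|1-z|)\big\}.$$
Put $u_0(z)=\log|(1+z)/2|$.

**Lemma 5.**

(a) *$u$ is an even potential. It satisfies $u(1/z)=u(z)-\log|z|$, $u\ge u_0$, $u(0)=-c$ and $u(1)=0$.*

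(b) *$u$ is harmonic off the imaginary axis and the set $\{|z|=1,\ u(z)=0\}$.*

(c) *$u(re^{i\theta})$ and $u^\sharp(re^{i\theta})$ are nonincreasing in $\theta\in[0,\frac\pi2]$. Both potentials are even, and hence dominated.*

(d) *Let $\delta_0$ be the left derivative of $u(e^x)$ at $x=0$. Then $\delta_0\le\delta$, $u^\vee=0$ on $[\delta_0,1-\delta_0]$, and $u(s)>\delta_0\log s$ for $0<s<1$.*

*Proof.* (a) Put $\varphi=\frac12\log(1+|z|^2)$. Rotations of the sphere preserve the class of functions $v-\varphi$ that are bounded above with $v$ subharmonic. So $u-\varphi$ inherits the modulus of continuity of $\psi-\varphi$, and $u$ is a potential. It also inherits the symmetries of $\psi$. The rest follows because $u_0$ and $(c/\log2)u_0$ are minorants of $\psi$.

(b) Near any other point, the Poisson modification of $u$ in a small disc stays below both terms defining $\psi$.

(c) Let $0<\beta<\frac\pi2$, let $\sigma$ be the reflection in the line at angle $\beta$, and put $\Omega_\beta=\{\beta-\frac\pi2<\arg z<\beta\}$. On $\Omega_\beta$ we have $|\operatorname{Re}\sigma z|\le|\operatorname{Re}z|$, so $\psi\circ\sigma\le\psi$. On its boundary $\sigma z=\pm z$.

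The function equal to $\max(u,u\circ\sigma)$ on $\Omega_\beta$ and to $u$ elsewhere is therefore a subharmonic minorant of $\psi$. Hence $u\circ\sigma\le u$ on $\Omega_\beta$, which gives the monotonicity. The same argument applies to $u^\sharp$, which is the largest subharmonic minorant of
$$\min\{-\log2+\log\max|1\pm\zeta|,\ -c+\log^+|\zeta|\}.$$

(d) Take an optimal dual polynomial for $d=\lfloor\delta n\rfloor$, scaled so that $\sum|P[j]|=1$. Then $\sum_kP^\sharp[k]=P(0)\lesssim e^{-cn}$. So $|P|\lesssim e^{n\psi}$, and therefore $|P|\lesssim e^{nu}$. The sign conditions force $\sum_{j<d}|P[j]|\ge\frac12$. Cauchy's estimate now gives $u(r)\ge\delta\log r$ for $r<1$, so $\delta_0\le\delta$.

By (a), the right derivative of $u(e^x)$ at $0$ is $1-\delta_0$, which gives the claim on $u^\vee$. Finally, suppose $u(s)=\delta_0\log s$ for some $s<1$. Convexity and analyticity extend this equality to all of $(0,1)$, contradicting $u(0)=-c$. ∎

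Define $p_0\in(0,\frac12)$ by $H(p_0)=c$. Let $w_E=2p_0(1-p_0)$, the Elias–Bassalygo distance at this rate.

**Lemma 6.** *There is $\theta_0\in(0,\frac\pi2)$, with $\theta_0/\pi$ irrational, such that $u$ vanishes on an arc of the unit circle around $e^{i\theta_0}$. It is smooth up to this arc from each side. Its inner and outer radial derivatives there are $g(\theta)$ and $1-g(\theta)$, where*
$$\max(\delta_0,w_E)<g(\theta_0)<\tfrac12.$$

*Proof.* By Lemma 5(c), the zeros of $u(e^{i\theta})$ in $[0,\frac\pi2]$ form an interval $[0,\theta_*]$. If $\theta_*=0$, then $u$ is harmonic at $1$, which forces $\delta_0=\frac12$. So $\theta_*>0$.

By Schwarz reflection, the inner radial derivative $g$ is real-analytic on $(-\theta_*,\theta_*)$, with $g(0)=\delta_0$. It is nondecreasing on $[0,\theta_*)$ by Lemma 5(c). It is not constant, since otherwise $u=\delta_0\log|z|$ in the right half-disc. So it is strictly increasing.

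The outer derivative is $1-g$, so the Riesz measure on the arc is $(1-2g)\,d\theta/2\pi$. Hence $\delta_0<g<\frac12$ on $(0,\theta_*)$. It remains to show that $g_*=\lim_{\theta\uparrow\theta_*}g(\theta)$ exceeds $w_E$.

*Case $\theta_*<\frac\pi2$.* Near $\theta_*$, the function $u(e^{i\theta})$ is a smooth function plus
$$\frac1{2\pi}\int_0^{\theta_*}(1-2g(\phi))\log|\theta-\phi|\,d\phi.$$
If $g_*<\frac12$, this gives $u(e^{i(\theta_*+x)})\ge c'x\log(1/x)-O(x)>0$ for small $x>0$. That contradicts $u\le\psi$. So $g_*=\frac12>w_E$.

*Case $\theta_*=\frac\pi2$.* Now $u=0$ on the whole circle, and $u(i)\le\psi(i)$ gives $c\le\frac12\log2$. Let $2p>0$ be the Riesz mass of the open unit disc. The exterior has the same mass, and the circle has mass at least $1-2g_*$. The total mass is 1, so $2p\le g_*\le\frac12$. We show that $c\le H(p)$, which gives $g_*\ge2p_0>w_E$.

The Green representation in the disc is
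$$u(z)=\int_0^1\log\Big|\frac{z^2+x}{1+xz^2}\Big|\,d\lambda(x),$$
where $\lambda$ has mass $p$. We claim that
$$\int\log|X-x|\,d\lambda(x)\le-c+\tfrac12\log(1+X)\qquad(X\ge0).$$
For $X\le1$, the left side is at most $u(i\sqrt X)$. For $X\ge1$, it is at most $\frac14\log X\le\frac12\log\frac{1+X}2$.

Choose $x_1,\dots,x_m\in[0,1]$ whose empirical measures tend to $\lambda/p$. Use Hartogs' lemma for $X\le1$ and the same direct bound for $X\ge1$. With $t=1/(1+X)$ and $B=m/(2p)-m$, we obtain
$$\sup_{0\le t\le1}\Big|t^B\prod_i\big(1-(1+x_i)t\big)\Big|\le e^{-cm/p+o(m)}.$$
By Müntz's formula, the $L^2[0,1]$ distance from $t^B$ to the span of $t^{B+1},\dots,t^{B+m}$ is
$$(2B+1)^{-1/2}\binom{2B+1+m}m^{-1}\ge e^{-mH(p)/p-o(m)},$$
where we used $2B+1+m\le m/p$. Hence $c\le H(p)$. ∎

## 5. Proof of Theorem A

Suppose that $R(\delta)=R_{\rm LP}(\delta)$. Along a sequence of lengths there are then codes $C$ with $\rho=e^{-cn+o(n)}$ and distance $d\ge(\delta_0-o(1))n$. After appending $o(n)$ zeros, we may assume that every fixed integer eventually divides $n$.

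### 5.1 The distance distribution is flat

**Lemma 7.** *We have $a_j\lesssim\rho e^{-nu^\vee(j/n)}$ for all $j$. In particular, $a_j\lesssim\rho$ for $1\le j\le(1-\delta_0)n$.*

*Proof.* Put
$$M=\max_ja_je^{nu^\vee(j/n)},\qquad M'=\max_ka'_ke^{n(u^\sharp)^\vee(k/n)}.$$
Apply (2) to $q^{n/L}$, where $q$ approximates $u$ as in Lemma 4. Use (3) on the left and Cauchy's estimate on the right. This gives $M\lesssim e^{2\eta n}M'$.

Next let $q$ be a dual approximant of $u$, and fix $0<s<1$. By evenness and convexity, $u(sz)\ge u(z)+u(s)$ on $[-1,1]$. So $q_s^\sharp\ge e^{L(u^\sharp+u(s)-\eta)}$ on $[0,\infty)$. Apply (2) to $q_s^{n/L}$, this time using (3) on the right:
$$M'e^{n(u(s)-\eta)}\lesssim\sum_ja_js^jq^{n/L}[j]\lesssim e^{\eta n}(\rho+s^{\delta_0n}M).$$
Since $\eta$ is arbitrary, $Me^{nu(s)}\lesssim\rho+s^{\delta_0n}M$. By Lemma 5(d), the last term can be absorbed on the left. Letting $s\uparrow1$ gives $M\lesssim\rho$. ∎

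### 5.2 It does not oscillate at frequency $\theta_0$

Fix $w_1,w_2$ with $\max(\delta_0,w_E)<w_1<w_2<g(\theta_0)$. Write $B_w(j)=\binom njw^j(1-w)^{n-j}$.

**Lemma 8.** *There are $\kappa>0$, a neighbourhood $I_0$ of $\theta_0$, and weights $0\le b_w(j)\le B_w(j)$ such that, uniformly in $w\in[w_1,1-w_1]$ and $\pm\theta\in I_0$,*
$$\sum_j\big(B_w(j)-b_w(j)\big)\lesssim e^{-\kappa n},\qquad\sum_ja_jb_w(j)\lesssim\rho,\qquad\Big|\sum_ja_jb_w(j)e^{ij\theta}\Big|\lesssim\rho e^{-\kappa n}.$$

*Proof.* Write $w_1=2p_1(1-p_1)$ with $p_0<p_1<\frac12$. Choose $c_1\in(c,H(p_1))$, and then $K$ with $1/(Kp_1)<c_1-c$.

For $w=2p(1-p)$ with $p\in[p_1,\frac12]$, let $\bar\nu$ be the restriction of $\nu$ to $\{e:\nu(e)\le e^{-c_1n}\}$. By Hoeffding's inequality, the deleted mass is exponentially small. Put
$$b_w(j)=\sum_{|e\oplus e'|=j}\bar\nu(e)\bar\nu(e').$$
For $w>\frac12$ put $b_w(j)=b_{1-w}(n-j)$. The first claim follows.

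For uniform $y\in\{0,1\}^n$, define $\mu_y(e)=\rho^{-1}\bar\nu(e)\mathbf 1_C(y\oplus e)$. Let $t\in\{\mathbf 0,\mathbf 1\}$, and let $\Phi(e,e')$ be invariant under simultaneous permutations of coordinates. Then
$$\mathbb E_y\sum_{e,e'}\mu_y(e)\mu_{y\oplus t}(e')\Phi(e,e')=\rho^{-1}\sum_{e,e'}\bar\nu(e)\bar\nu(e')\Phi(e,e')\,a_{|e\oplus e'\oplus t|}.\tag{4}$$

Take $t=\mathbf 0$ and $\Phi=k$. The diagonal contributes at most $\rho^{-1}e^{-c_1n}e^{n/(Kp_1)}\le1$. The measure $\nu(e)\nu(e')k(e,e')$ is a probability measure under which $|e\oplus e'|$ is binomial with parameter at most $\frac12$. So the distances $1\le j\le n/2$ contribute $\lesssim1$, by Lemma 7. Larger distances contribute at most $\rho^{-1}\sum_ja_j\binom nj2^{-n}=1$. Thus $\mathbb E_yD(\mu_y)\lesssim1$.

Now use (4) with $t=\mathbf 0$ for $w\le\frac12$ and $t=\mathbf 1$ for $w>\frac12$. Taking $\Phi=1$ gives the second claim, since $D$ bounds the squared mass. Taking $\Phi=e^{\pm i\theta|e\oplus e'|}$ gives the third, by Proposition 3 and Cauchy–Schwarz in $y$. ∎

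Decrease $\kappa$ so that $\kappa\le2(w_2-w_1)^2$.

### 5.3 A potential that exceeds the obstacle

Choose a small closed interval $I\subset I_0\cap(0,\theta_*)$ around $\theta_0$ and a small $x_0>0$. Put
$$Q=\{e^{x\pm i\theta}:|x|\le x_0,\ \theta\in I\}.$$
By Lemma 6, we can arrange that $\partial u/\partial\log|z|$ stays in a compact subset of $(w_2,1-w_2)$ on $Q$.

Let $h$ be harmonic in the half-disc $\mathbb D_+=\{|z|<1,\ \operatorname{Re}z>0\}$, with the following boundary values. They are smooth, conjugation-symmetric, in $[0,1]$, not identically zero, and supported on the arcs $e^{\pm iI}$. Then $h$ is Lipschitz, by odd reflection in the diameter. Extend it by $h=0$ on $\operatorname{Re}z\le0$, and by
$$h(z)=\max\{h(1/\bar z)-\Lambda\log|z|,\,0\}\qquad(\operatorname{Re}z>0,\ |z|>1).$$
For large $\Lambda$, $h$ vanishes on $\{|z|\ge1\}\setminus\operatorname{int}Q$.

Put $v=u+\epsilon h$. For small $\epsilon\in(0,\kappa/2)$ the following hold.

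**(i) $v$ is a potential.** Where $h=0$, the sub-mean inequality holds because $v\ge u$. Where $h>0$ off the arcs, $h$ is harmonic. On the arcs, the radial derivative of $v$ jumps by $1-2g-O(\epsilon)>0$.

**(ii) $v^\sharp$ is dominated.** For $|\zeta|\ge1$ we have $v^\sharp=u^\sharp$. In $\mathbb D_+$, the function $v^\sharp$ is harmonic and satisfies $v^\sharp(-\zeta)\le v^\sharp(\zeta)$, by the construction of $h$. So it suffices to prove $v^\sharp(re^{2i\beta})\le v^\sharp(r)$ for $r<1$ and $0<\beta\le\frac\pi4$.

Use the notation from the proof of Lemma 5(c). The function $v^\sharp\circ\sigma-v^\sharp$ is subharmonic on $\Omega_\beta\cap\{|\zeta|<1\}\subset\mathbb D_+$. It is nonpositive on the two radii, where $\sigma\zeta=\pm\zeta$, and on the arc, where $v^\sharp=u^\sharp$. The maximum principle gives the claim.

**(iii) $v\le w_2\log|z|$ on $\partial Q\cap\{|z|\le1\}$.** Indeed, on this set $h=O(\log(1/|z|))$, and $u\le w'\log|z|$ for a fixed $w'>w_2$.

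Now put $\tilde v=(1-\lambda)v+\lambda u_0$, so that $\tilde v\le v$. Hopf's lemma gives $h(e^{-\tau})\ge c_h\tau$ for small $\tau$, with $c_h>0$. Also $u(e^{-\tau})\ge-\delta_0\tau$ and $u_0(e^{-\tau})\ge-\tau/2$. Choose a small rational $\lambda>0$, and then $s=e^{-\tau}$ with $\tau\in(0,\kappa/2)$ small. We obtain
$$\tilde v(s)>\delta_0\log s,\qquad\tilde v(0)=-c-\lambda(\log2-c)<-c+\delta_0\log s.\tag{5}$$

Let $q$ be a dual approximant of $v$ with error $\eta$, where $2\eta<\tilde v(s)-\delta_0\log s$. Put
$$P=q^{(1-\lambda)n/L}\Big(\frac{1+z}2\Big)^{\lambda n}.$$
Then $|P|\le e^{n(\tilde v+\eta)}$, and $P_s^\sharp$ has nonnegative coefficients. By (2),
$$\sum_ja_js^jP[j]\ge\rho P(s)\ge\rho e^{n(\tilde v(s)-\eta)}.\tag{6}$$

We need three bounds on the coefficients:
$$|P[j]|\lesssim e^{\eta n}\times\begin{cases}e^{\epsilon n}&\text{for all }j,\\1&\text{for }j\le w_2n,\\e^{nu^\vee(j/n)}&\text{for }j\ge(1-w_2)n.\end{cases}\tag{7}$$
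The first is Cauchy's formula on the unit circle, where $v\le\epsilon$, and where $v\le0$ off the arcs $e^{\pm iI}$. For the second, replace those arcs by $\partial Q\cap\{|z|\le1\}$ and use (iii).

For the third, the infimum defining $u^\vee(j/n)$ may be taken over $r\ge1$. Use the circle $|z|=r$, pushed outward to $\partial Q$ wherever it meets $Q$. On this contour $h=0$. Moreover, $u(z)-\frac jn\log|z|$ decreases radially in $Q$, so on the contour it is at most $u(r)-\frac jn\log r$.

### 5.4 The contradiction

Put $m(w)=(n+1)s^{n+1}(w+s(1-w))^{-n-2}$. The beta integral gives $\int_0^1B_w(j)m(w)\,dw=s^j$. The AM–GM inequality gives $m(w)\lesssim s^{wn}$. Define
$$\chi_j=\int_{w_1}^{1-w_1}b_w(j)m(w)\,dw\in[0,s^j].$$
Lemma 8 and the bound $B_w(j)\le e^{-2n(w-j/n)^2}$ give:

- $\sum_ja_j\chi_j\lesssim\rho s^{\delta_0n}$;
- $|\sum_ja_j\chi_je^{-ij\theta}|\lesssim\rho e^{-\kappa n}$ for $\pm\theta\in I$;
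- $s^j-\chi_j\lesssim e^{-\kappa n}$ for $w_2n\le j\le(1-w_2)n$.

Put $Z=\rho s^{\delta_0n}e^{\eta n}$, and note that $e^{(\epsilon-\kappa)n}\le s^{\delta_0n}$. First,
$$\Big|\sum_ja_j\chi_jP[j]\Big|=\Big|\frac1{2\pi}\int_{-\pi}^{\pi}P(e^{i\theta})\sum_ja_j\chi_je^{-ij\theta}\,d\theta\Big|\lesssim Z.$$
Here we use the second estimate above on $\pm I$ and the first estimate elsewhere.

Second, every term of $\sum_ja_j(s^j-\chi_j)|P[j]|$ is $\lesssim Z$:

- For $j=0$, use (5). For $0<j<d$, we have $a_j=0$.
- For $j\ge d$ with $j\le w_2n$ or $j\ge(1-w_2)n$, use Lemma 7, (7) and $s^j\le s^d$.
- For the remaining $j$, use Lemma 7, (7) and the third estimate above.

So the left side of (6) is $\lesssim\rho s^{\delta_0n}e^{\eta n}$. This contradicts the choice of $\eta$ and proves Theorem A. ∎

## 6. Sphere packings: test functions and flatness

Sections 6–8 depend only on §2, and they reuse letters from §§3–5. The Fourier transform has kernel $e^{-2\pi ix\cdot\xi}$.

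Suppose that Theorem B fails. Periodic packings come arbitrarily close to $\Delta_n$. So along a sequence of dimensions there are periodic sets $\mathcal X\subset\mathbb R^n$ with one point per unit volume and minimum distance at least $(1/\pi-o(1))\sqrt n$.

Let $A$ be the average, over $x\in\mathcal X$, of $\sum_{x'\ne x}\delta_{x'-x}$. Put
$$\Theta(\sigma)=\int e^{-\pi\sigma|x|^2}dA(x).$$
Write $t=\log(|x|/\sqrt n)$ and $\omega=2\pi^{n/2}/\Gamma(n/2)$. The *profile* of a radial function $f$ is $F(t)=\omega|x|^nf(x)$. Let $\alpha$ be the image of $dA/(\omega|x|^n)$ on the $t$-line. Then $\int f\,dx=\int F\,dt$ and $\int f\,dA=\int F\,d\alpha$.

The measure $\alpha$ is supported on $t\ge t_0-o(1)$, where $t_0=-\log\pi$. A volume comparison gives $\alpha([t,t+1])\le C^n$ for all $t$.

For $\tau>0$, let $A_\tau$ and $\alpha_\tau$ be these measures multiplied by $e^{-\pi\tau|x|^2}$. Let $\mathcal S_\tau$ be the Fourier transform of $\delta_0+A_\tau$. For continuous integrable $f$ with $\hat f$ integrable, Poisson summation gives
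$$f(0)+\int f\,dA_\tau=\int\hat f\,\mathcal S_\tau,\qquad\tau^{-n/2}e^{-\pi|\xi|^2/\tau}\le\mathcal S_\tau(\xi)\le C_\tau^n.\tag{8}$$

### 6.1 The extremal function

By Stirling's formula, uniformly on closed half-planes in $\operatorname{Re}z>-1$,
$$\gamma_n(z):=\int e^{-\pi|x|^2}e^{nzt}dx=(1+O(1/n))(1+z)^{-1/2}e^{n\ell(z)},$$
where $\ell(z)=\frac{1+z}2\log(1+z)-\frac z2\log(2\pi e)$. On $|\operatorname{Re}z|<1$, define $U$ by
$$U(0)=0,\qquad U'(z)=\tfrac12\log\Big(\frac z{2\pi}\cot\frac{\pi z}2\Big).$$
Then $U'(0)=t_0$ and $\operatorname{Re}U(iy)=0$. Also $U''$ is bounded on closed substrips.

Put $E=U-\ell$. Direct computation gives $E'(z)+E'(-1-z)=0$. Hence $E(z)=E(-1-z)$, $E$ extends to $-2<\operatorname{Re}z<1$, and $E(0)=E(-1)=0$. It follows that
$$B(y):=\operatorname{Re}U(-1+iy)=\operatorname{Re}\big(\ell(-1+iy)-\ell(iy)\big),\qquad B'(y)=-\tfrac12\operatorname{arccot}y\quad(y>0).$$

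Call $q$ *admissible* if $q(z)=\epsilon z^2+q_0(z)+(\text{a real affine function})$, where $\epsilon>0$ and:

- $q_0$ is entire and real on $\mathbb R$, and $q_0'$ is bounded on vertical strips;
- $\operatorname{Re}q_0(iy)=0$;
- $B(y)+\operatorname{Re}q_0(-1+iy)$ is nonincreasing for $y>0$.

For admissible $q$, the function $V=U+q$ satisfies, for some $x_0>0$,
$$\operatorname{Re}V(x+iy)\le V(x)-\epsilon y^2/2\qquad(-1<x\le x_0).\tag{9}$$
Indeed, for $x\le0$, Poisson's formula in the strip expresses $\operatorname{Re}(U+q_0)$ as a convolution of two even functions that decrease in $|y|$. So it is largest at $y=0$. For small $x>0$, its second $y$-derivative is $O(x)$ uniformly in $y$, because it vanishes at $x=0$.

In particular $V''\ge\epsilon$ on $(-1,x_0]$, and $V'$ increases there from $-\infty$. Put $V^\vee(t)=\min_{-1<x\le x_0}(V(x)-xt)$.

### 6.2 Test functions

Let $m(z)=e^{n(E(z)+q(z))}/(1-nz)$. This function is holomorphic and rapidly decreasing near the strip $-1\le\operatorname{Re}z\le0$. On that strip it is therefore an absolutely convergent integral $\int\lambda(r)e^{nzr}dr$, with $\lambda$ real. Define
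$$f(x)=\int\lambda(r)\exp(-\pi e^{2r}|x|^2)\,dr,\qquad g=\hat f.$$
Both functions are continuous and integrable, with $f(0)=e^{nq(0)}$ and $g(0)=m(-1)>0$. Their profiles are
$$F(t)=\frac n{2\pi i}\int\gamma_n(z)m(-1-z)e^{-nzt}dz,\qquad G(t)=\frac n{2\pi i}\int\gamma_n(z)m(z)e^{-nzt}dz,\tag{10}$$
integrated along $\operatorname{Re}z=-\frac12$. The contour for $F$ may be moved freely in $|\operatorname{Re}z|<1$.

From (10), $|F|+|G|\le C^ne^{nt/2}$. So the region $t<-T$ contributes at most $C_\tau^ne^{-nT/2}$ to integrals against $\mathcal S_\tau$. This is negligible once $T$ is large.

**Lemma 9.** *For fixed $T$ and large $n$, $G$ is positive on $[-T,\infty)$. Uniformly in $t$,*
$$G(t)=e^{nV^\vee(t)+o(n)}\ \text{ on }[-T,V'(0)],\qquad G(t)=e^{nV(0)-t+o(n)}\ \text{ on }[V'(0),\infty).$$

*Proof.* Define $G_0$ like $G$, but without the factor $1/(1-nz)$. Then
$$G(t)=\int_{-\infty}^tG_0(t')e^{t'-t}dt'.$$
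For $t'\in[-T-1,V'(x_0)]$, move the contour for $G_0$ to $\operatorname{Re}z=x$, where $V'(x)=t'$. By (9), Laplace's method applies uniformly. It shows that $G_0(t')$ is positive and equals $e^{nV^\vee(t')+o(n)}$.

Outside this interval, use $|G_0(t')|\lesssim e^{n(V(x)-xt')}$, with $x$ the saddle point of the nearer endpoint. The function $V^\vee$ increases strictly up to $V'(0)$ and decreases strictly afterwards. So these tails are exponentially smaller than the positive contribution from $t'$ near $\min(t,V'(0))$. That contribution gives the stated values. ∎

**Lemma 10 (flatness).** *We have $\alpha([-T,T])\lesssim1$ for every $T$. Hence $\Theta(b)\lesssim b^{-n/2}$ uniformly in $b\ge b_0$, for every $b_0>0$.*

*Proof.* Take $q(z)=\epsilon z(1+z)$. Then $q(-1-z)=q(z)$, $V(0)=0$ and $V'(0)=t_0+\epsilon$. By (9) and (10), $|F(t)|\lesssim e^{n(V(x)-xt)}$, locally uniformly in $x\in(-1,x_0]$. Lemma 9 therefore gives $|F|\lesssim G$ on every half-line $[-T',\infty)$. Taking a small fixed $x>0$ gives $|F|\ll G$ on $[t_0+\frac32\epsilon,\infty)$.

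Dilate $\mathcal X$ by $e^{2\epsilon}$, and mark the resulting objects with primes. The identity in (8) still holds, with $0\le\mathcal S'_\tau\le C_\tau^n$. Put $Z=\int g\,dA'_\tau\ge0$. Then
$$Z\le g(0)+Z=\int f\mathcal S'_\tau\lesssim1+\int g\,\mathcal S'_\tau=2+\int f\,dA'_\tau\le2+e^{-\kappa n}Z$$
for some $\kappa>0$. So $Z\lesssim1$. By Lemma 9,
$$\alpha([-T,T])\lesssim\exp\big(n(2\epsilon+\pi\tau e^{2T+4\epsilon})\big).$$
Let $\epsilon,\tau\to0$.

For the second claim, the profile of $b^{n/2}e^{-\pi b|x|^2}$ is $\lesssim1$ everywhere. For large $t$ it is at most $\exp(-ne^t)$, which outweighs the crude bound $\alpha([t,t+1])\le C^n$. ∎

## 7. A flat packing has no slow oscillation

**Proposition 11.** *Uniformly for $(a,b)$ in compact subsets of $(0,1)\times(0,\frac1{64\pi}]$,*
$$|\Theta(b+ia)|\ll b^{-n/2}.$$

This is a robust form of the fact that an integral lattice has at most one point per unit volume.

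*Proof.* Suppose not. Along a subsequence, with $(a,b)$ converging in the compact set, we then have $|\Theta(b+ia)|\gtrsim b^{-n/2}$. Let $\phi_\sigma$ be the centred Gaussian density with covariance $\sigma\,\mathrm{Id}$. Put $v=1/(4\pi b)\ge16$.

**Step 1: choosing a centre.** For a finite measure $\mu\ge0$, put
$$\mathcal B(\mu)=\iint e^{-i\pi a|x-x'|^2}d\mu\,d\mu,\qquad D_\sigma(\mu)=\int\frac{(\mu*\phi_\sigma)^2}{\phi_{v+\sigma}}.$$
Then $|\mathcal B(\mu)|\le\mu(\mathbb R^n)^2\le D_\sigma(\mu)$.

Let $\mu_y=\sum_{x\in\mathcal X}\phi_v(x-y)\delta_{x-y}$, with $y$ uniform in a period cell. Gaussian integration gives
$$\mathbb E\,\mathcal B(\mu_y)=b^{n/2}(1+\Theta(b+ia)),\qquad d_\sigma:=\mathbb E\,D_\sigma(\mu_y)=\int\phi_{2v\sigma/(v+\sigma)}\,d(\delta_0+A).$$
By Lemma 10, $d_1\lesssim1$, and $d_\sigma\lesssim e^{\sigma n}(4\pi\sigma)^{-n/2}$ for $\sigma\le\frac1{4\pi}$.

Enumerate the positive rationals as $\sigma_1,\sigma_2,\dots$. By averaging, some $y$ satisfies
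$$|\mathcal B(\mu_y)|\gtrsim\sum_i2^{-i}D_{\sigma_i}(\mu_y)/d_{\sigma_i}.$$
Normalize this $\mu_y$ to a probability measure $\mu$. Then
$$|\mathcal B(\mu)|\gtrsim1,\qquad D_\sigma(\mu)\lesssim d_\sigma\quad\text{for each rational }\sigma>0.$$

Let $X\sim\mu$, $S_m=S_m(X)$ and $N\sim\phi_1$. We choose constants in the following order: a small rational $\vartheta$, a large $K$, a small $\eta$, a large $k$, and a large $m$.

**Step 2: the large spectrum is sparse.** For a complex measure $\mu'$ with $|\mu'|\le\mu$, put
$$\operatorname{Spec}(\mu')=\{\xi:|\widehat{\mu'}(\xi)|\ge e^{-\eta^2n}\}.$$
We claim that every $\eta\sqrt n$-separated set $\Xi\subset\operatorname{Spec}(\mu')$ satisfies
$$\sum_{\xi\in\Xi}e^{-4\pi^2\sigma|\xi|^2}\lesssim e^{2\eta^2n}d_\sigma.\tag{11}$$

Use the Bessel–Bombieri inequality $\sum_i|\langle h,e_i\rangle|^2\le\|h\|^2\max_i\sum_j|\langle e_i,e_j\rangle|$ in $L^2(\phi_{v+\sigma})$. Take the $e_i$ to be characters and $h=(\mu'*\phi_\sigma)/\phi_{v+\sigma}$, after modulating $\mu'$. For any finite $\Xi\subset\operatorname{Spec}(\mu')$ and any $\xi_0$, this gives
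$$\sum_{\xi\in\Xi}e^{-4\pi^2\sigma|\xi-\xi_0|^2}\lesssim e^{2\eta^2n}d_\sigma\max_{\xi\in\Xi}\sum_{\xi'\in\Xi}e^{-32\pi^2|\xi-\xi'|^2}.\tag{12}$$

Suppose $r\ge\eta/2$, and $\Xi$ is $\frac r2\sqrt n$-separated and lies in a ball of radius $r\sqrt n$. With $\sigma=1$, (12) gives
$$|\Xi|e^{-4\pi^2r^2n}\lesssim e^{2\eta^2n}\big(1+|\Xi|e^{-8\pi^2r^2n}\big),$$
so $|\Xi|\le e^{5\pi^2r^2n}$. The spectrum in such a ball is thus covered by $e^{5\pi^2r^2n}$ balls of half the radius.

Iterate until the radius is below $\frac\eta2\sqrt n$. We find that an $\eta\sqrt n$-separated subset of the spectrum has at most $e^{7\pi^2r^2n}$ points in any ball of radius $r\sqrt n$. For such a set the last sum in (12) is $O(1)$, which proves (11).

**Step 3: sums rarely collide.** For a measure $\lambda\ge0$, put
$$\mathcal E_\sigma(\lambda)=\iint e^{-|x-x'|^2/4\sigma}d\lambda\,d\lambda=(4\pi\sigma)^{n/2}\int|\hat\lambda|^2e^{-4\pi^2\sigma|\xi|^2}d\xi.$$
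Put $\mathcal V=(2\pi e(mv+1))^{n/2}$. Let $\Omega$ be the set where the density of $S_m+N$ exceeds $e^{\vartheta n}/\mathcal V$. Its volume is at most $e^{-\vartheta n}\mathcal V$, so its $\phi_{mv+1}$-measure is exponentially small. By Lemma 1, $\Pr(S_m+N\in\Omega)\ll1$.

Let $\lambda$ be the law of $S_m$, restricted to those $x$ for which
$$\Pr(x+N\notin\Omega,\ |N|\le2\sqrt n)\ge\tfrac12.$$
The deleted mass is $\ll1$. Every ball of radius $r\sqrt n$ has $\lambda$-mass $\lesssim e^{\vartheta n}(2\pi e(r+2)^2)^{n/2}/\mathcal V$. Integrating over $r$ gives, for $K$ large in terms of $\vartheta$,
$$\mathcal E_K(\lambda)\lesssim e^{2\vartheta n}(4\pi K)^{n/2}/\mathcal V.\tag{13}$$
Modulating $\lambda$ cannot increase $\mathcal E_K$, because $\lambda\ge0$. So for small $\eta$, the integral of $|\hat\lambda|^2$ over any ball of radius $\eta\sqrt n$ is $\lesssim e^{3\vartheta n}/\mathcal V$.

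Put $\lambda'=\lambda*\mu^{*k}$, and split the Fourier integral for $\mathcal E_\vartheta(\lambda')$ into two parts.

- The complement of $\operatorname{Spec}(\mu)$ contributes at most $e^{-2k\eta^2n}\mathcal E_K(\lambda)$. By (13), this is $\lesssim1/\mathcal V$ for a choice of $k$ independent of $m$.
- Cover $\operatorname{Spec}(\mu)$ by balls of radius $\eta\sqrt n$ around a maximal separated subset. On the ball around $\xi_0$ we have $|\xi|^2\ge(1-\vartheta)|\xi_0|^2-\eta^2n/\vartheta$. Sum over the balls using (11) with $\sigma=\vartheta(1-\vartheta)$.

Together these give
$$\mathcal E_\vartheta(\lambda')\lesssim e^{O(\vartheta)n}/\mathcal V.\tag{14}$$

**Step 4: oscillation forces collisions.** Let $X'$ be an independent copy of $X$. Since $|\mathcal B(\mu)|\le\beta_{2\pi a}(X,X')$, Lemma 2 gives a measure $\mu'$ with $|\mu'|\le\mu$ and $\mathbb E|\widehat{\mu'}(aS_{m+k})|\gtrsim1$. Hence
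$$\Pr\big(aS_{m+k}\in\operatorname{Spec}(\mu')\big)\gtrsim1.$$
For large $m$, Lemma 1 also gives $\Pr(|S_{m+k}|^2>(1+\vartheta)mvn)\ll1$. Put $\varrho^2=a^2(1+\vartheta)mv$. The set
$$\{x:\ ax\in\operatorname{Spec}(\mu'),\ |ax|\le\varrho\sqrt n\}$$
therefore has $\lambda'$-mass $\gtrsim1$.

Apply (11) with a rational $\sigma$ within a factor $1+\vartheta$ of $1/(8\pi^2\varrho^2)$. It shows that this set is covered by at most
$$e^{O(\vartheta)n}(2\pi e\varrho^2)^{n/2}\le e^{O(\vartheta)n}a^n\mathcal V$$
balls of radius $\eta\sqrt n/a$. For $\eta\le a\vartheta$, Cauchy–Schwarz gives
$$\mathcal E_\vartheta(\lambda')\gtrsim e^{-O(\vartheta)n}a^{-n}/\mathcal V.$$
Since $a$ is bounded away from $1$, this contradicts (14) when $\vartheta$ is small. ∎

## 8. Proof of Theorem B

### 8.1 A window without oscillation

We have $e^{2U'(iy)}=\frac y{2\pi}\coth\frac{\pi y}2$. Fix $y_0$ so large that
$$\beta_0:=\frac1{4\pi e^{2U'(iy_0)}}=\frac{\tanh(\pi y_0/2)}{2y_0}<\frac1{256\pi}.$$
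The fact that makes Proposition 11 applicable is
$$2y_0\beta_0=\tanh(\pi y_0/2)<1.$$

Put $k_\beta(x)=(\pi\beta|x|^2)^{n/4}e^{-\pi\beta|x|^2}/\Gamma(n/4)$. This is a probability density with respect to $d\beta/\beta$, exponentially concentrated at $\beta=1/(4\pi e^{2t})$. Let $\mathcal I$ be a small interval around $\beta_0$, and put
$$\chi(t)=\int_{\mathcal I}k_\beta\,\frac{d\beta}\beta\in[0,1].$$
By Lemma 10 and the decay of $\chi$, we have $\int\chi\,d\alpha\lesssim1$.

We claim that there are $\kappa>0$, an interval $J=[t_1,t_2]$ around $U'(iy_0)$, and a neighbourhood $I_0$ of $y_0$, such that for all $\tau\in(0,\beta_0]$,
$$1-\chi\le e^{-\kappa n}\ \text{ on }J,\qquad\Big|\int\chi(t)e^{-inyt}d\alpha_\tau\Big|\lesssim e^{-\kappa n}\ \text{ for }\pm y\in I_0.\tag{15}$$
The first statement is the concentration of $k_\beta$. For the second, the gamma integral and Stirling's formula give
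$$\int_0^\infty k_\beta(x)\beta^{iny/2}e^{-2\pi iy\beta|x|^2}\frac{d\beta}\beta=c_n(y)e^{-inyt},\qquad|c_n(y)|\sim|1+2iy|^{-1/2}.$$
So the integral in (15) has modulus
$$\lesssim\int_{\mathcal I}\int_0^\infty(4\beta_1\beta_2)^{n/4}\,\big|\Theta(\tau+\beta_1+\beta_2+2iy\beta_2)\big|\,\frac{d\beta_2}{\beta_2}\frac{d\beta_1}{\beta_1}.$$
By Lemma 10, the integrand is $\lesssim(4\beta_1\beta_2/(\beta_1+\beta_2)^2)^{n/4}$. So the region where $\beta_2/\beta_1$ lies outside a small neighbourhood of $1$ contributes an exponentially small amount. Inside that neighbourhood, Proposition 11 applies. This proves (15).

### 8.2 The perturbation

Choose a closed interval $I\subset I_0\cap(0,\infty)$ around $y_0$, and $x_2\in(0,\frac12)$. Take them so small that $\operatorname{Re}U'$ lies in the interior of $J$ on
$$\mathcal R=\{|\operatorname{Re}z|\le x_2,\ |\operatorname{Im}z|\in I\}.$$
Put
$$h(y)=c_\Lambda y^2\big(e^{-\Lambda(y-y_0)^2}+e^{-\Lambda(y+y_0)^2}\big),\qquad\text{with $c_\Lambda$ defined by}\quad\int_{\mathbb R}\frac{\pi h(y)\,dy}{4\sinh^2(\pi y/2)}=1.$$
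Then $c_\Lambda=O(\sqrt\Lambda)$. So for large $\Lambda$, $h(y)\le y^2/8$ whenever $|y|\notin\operatorname{int}I$.

Write $h(y)=\int_0^\infty\tilde h(r)\cos(ry)\,dr$, and put
$$\Psi(z)=\int_0^\infty\tilde h(r)\frac{\sinh(r(1+z))}{\sinh r}\,dr.$$
Since $\tilde h$ has Gaussian decay, $\Psi$ is entire and $\Psi'$ is bounded on vertical strips. We have $\operatorname{Re}\Psi(iy)=h(y)$, $\operatorname{Re}\Psi(-1+iy)=0$ and $\Psi(0)=\Psi(-1)=0$. The Poisson kernel of the strip gives $\Psi'(0)=-1$.

Define $q$ and $W$ by
$$q(-1-z)=\epsilon\big(z^2+2z+4\Psi(z)\big),\qquad W(z)=U(z)+q(-1-z).$$
For small $\epsilon$, the function $B+4\epsilon h$ decreases on $(0,\infty)$, so $q$ is admissible. We have $q(0)=-\epsilon$, $q(-1)=0$ and $W'(0)=t_0-2\epsilon$.

For small $\epsilon$ there is also $\iota>0$, independent of $\epsilon$, such that
$$t_1+\iota\le\operatorname{Re}W'\le t_2-\iota\ \text{ on }\mathcal R,\qquad\sup_y\operatorname{Re}W(iy)\le\tfrac12\min(\kappa,\iota x_2).\tag{16}$$
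Let $f$ and $g=\hat f$ be the test functions of §6.2 for this $q$.

### 8.3 The left side of (8) is exponentially small

Up to polynomial factors in $n$, the integrand for $F$ in (10) is bounded by $e^{n\Phi_t(z)}$, where $\Phi_t(z)=\operatorname{Re}(W(z)-zt)$. Only $t\ge t_0-\epsilon$ matters, since $\alpha$ is supported there.

For $|y|\notin\operatorname{int}I$ we have $\operatorname{Re}W(iy)\le-\epsilon y^2/2$. Also $\operatorname{Re}W'(iy)\le t_0-2\epsilon+Cy^2$. By Taylor's formula, there is $x_1\in(0,x_2)$ such that
$$\Phi_t(x+iy)\le-\tfrac14\epsilon y^2-x\big(t-t_0+\tfrac32\epsilon\big)\qquad(0\le x\le x_1,\ |y|\notin\operatorname{int}I).\tag{17}$$

Let $\Gamma_x$ be the contour that follows $\operatorname{Re}z=x$ where $|\operatorname{Im}z|\in I$ and $\operatorname{Re}z=x_1$ elsewhere, with horizontal joins. From (16) and (17) we get three estimates.

- For $t_0-\epsilon\le t\le t_1$, $\Phi_t$ increases with $\operatorname{Re}z$ on $\mathcal R$ at rate at least $\iota$. The contour $\Gamma_{-x_2}$ gives $|F(t)|\ll1$.
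- For $t\ge t_2$, $\Phi_t$ decreases with $\operatorname{Re}z$ on $\mathcal R$ at rate at least $\iota+t-t_2$. The contour $\Gamma_{x_2}$ gives $|F(t)|\ll e^{-nx_1(t-t_2)}$.
- For $t\in J$, the imaginary axis gives $|F(t)|\lesssim e^{\kappa n/2}$.

Combine these with (15), Lemma 10, and the crude bound on $\alpha$ for large $t$. We obtain $\int(1-\chi)|F|\,d\alpha\ll1$.

To bound $\int\chi F\,d\alpha_\tau$, use $\Gamma_0$ and integrate over $t$ first. The two segments on the imaginary axis contribute $\lesssim e^{\kappa n/2}e^{-\kappa n}$, by (15) and (16). The rest of the contour contributes $\ll1$, by (17).

Finally, $f(0)=e^{-\epsilon n}$. So there is $\kappa_1>0$, independent of $\tau\in(0,\beta_0]$, such that
$$f(0)+\int f\,dA_\tau\lesssim e^{-\kappa_1n}.\tag{18}$$

### 8.4 The right side of (8) is not

By Lemma 9, $g$ is positive outside the negligible region $t<-T$. Use the lower bound for $\mathcal S_\tau$ in (8) near $t_\tau=\frac12\log(\tau/2\pi)$. There it equals $(\tau e)^{-n/2}=e^{-n(t_\tau+\ell(-1))}$. Hence
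$$\int g\,\mathcal S_\tau\gtrsim\exp\big(n(V^\vee(t_\tau)-t_\tau-\ell(-1))\big).$$
As $t\to-\infty$,
$$V^\vee(t)-t=\min_x\big(V(x)-(1+x)t\big)\longrightarrow V(-1)=E(-1)+\ell(-1)+q(-1)=\ell(-1).$$
So for small $\tau$ we have $\int g\,\mathcal S_\tau\gtrsim e^{-\kappa_1n/2}$. This contradicts (8) and (18), and proves Theorem B. ∎
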